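\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=26mm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\title{Non-uniqueness of admissible solutions for the 2D Euler equation\\ with data in critical Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there are $p_0<\infty$ and a velocity field $v^\circ\in L^2$, belonging to the critical Sobolev space $W^{1+2/p,p}$ for all $p_0\le p<\infty$, from which the unforced 2D Euler equation has infinitely many bounded admissible solutions $v\in C_tL^2$. For these exponents the classical uniqueness condition $s>1+2/p$ on data in $W^{s,p}$ is therefore sharp, endpoint included. The datum has an Osgood modulus of continuity, so the strain responsible for non-uniqueness must be created by the evolution. We create it by cutting the cores out of logarithmic vortices with weak Kelvin waves, and arranging them around a point over many scales. The exponent $p_0$ is large, and the case of $H^2$ remains open.
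\end{abstract}

\section{Introduction and main results}

This paper concerns the Euler equation on $[0,T]\times\R^2$,
\begin{equation}\label{eq:IE}
\partial_tv+\Div(v\otimes v)+\nabla\pi=0,\qquad \Div v=0,\qquad v|_{t=0}=v^\circ .
\end{equation}
A weak solution $v\in L^\infty_tL^2$ is \emph{admissible} if its energy $E=\frac12\|v\|_{L^2}^2$ satisfies $E(t)\le E(0)$ for a.e.~$t$. A datum with infinitely many admissible solutions is called \emph{wild}. We ask how regular a wild datum can be.

If $v^\circ\in L^2\cap W^{s,p}$ with $s>1+2/p$, there is a global Lipschitz solution \cite{KatoPonce}. By weak-strong uniqueness \cite{Wiedemann} it is the only admissible one. In the opposite direction, Mengual \cite{Mengual} proved the following.

\begin{thm}[Mengual]\label{thm:Mengual}
For every $0<\alpha<1$, the truncated power-law vortex $\chi(|x|)|x|^{-\alpha}x^\perp$ is the datum of infinitely many bounded admissible solutions $v\in C_tL^2$.
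\end{thm}

This gives wild data in $C^\gamma$ for each $\gamma<1$, with vorticity in $L^q$ for each $q<\infty$, and in $W^{s,p}$ for each $s<1+2/p$. In the Sobolev scale only the critical line $s=1+2/p$ is left. For $2<p<\infty$, the space $W^{1+2/p,p}$ consists of the fields $v\in W^{1,p}$ with $[\nabla v]_p<\infty$, where
\[
[f]_p^p:=\int_{\R^2}\int_{\R^2}\frac{|f(x)-f(y)|^p}{|x-y|^4}\dif x\dif y .
\]
Our main result settles the critical case for all large $p$.

\begin{thm}\label{thm:main}
There are $p_0<\infty$ and a divergence-free $v^\circ\in L^2$, whose vorticity is compactly supported and smooth away from the origin, such that
\[
v^\circ\in W^{1+2/p,p}(\R^2)\qquad\text{for all }p_0\le p<\infty,
\]
and such that, for every $T>0$, the equation \eqref{eq:IE} has infinitely many bounded admissible solutions $v\in C_tL^2$. The norm of $v^\circ$ in $L^2\cap W^{1+2/p_0,p_0}$ can be taken arbitrarily small.
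\end{thm}

No steady solution can serve as this datum. A field in a critical Sobolev space has gradient in BMO, and so $\|\nabla v^\circ\|_{L^q}\le Cq$ for large $q$. By Yudovich's energy method \cite{Yudovich63}, a solution which keeps this bound is unique among bounded admissible solutions. Roughly speaking, uniqueness persists as long as the strain on discs of radius $e^{-N}$ is $O(N)$. Our second result shows that smooth solutions with small critical norm can exceed this threshold by a power of $N$, in a short time. We write $K(x)=x^\perp/(2\pi|x|^2)$ for the Biot--Savart kernel.

\begin{thm}\label{thm:amplifier}
There are constants $k,C_*\ge3$ and $c_*>0$ with the following property. Let $\Gamma\ge1$, let $L$ be a sufficiently large integer, and put
\[
N=C_*L^k,\qquad S=L^{k+1/2}.
\]
Then there is a smooth solution $u=K*\omega$ of the Euler equation on $[-\Gamma L^{-1/2},0]$ such that:
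\begin{enumerate}[(a)]
\item $\omega$ has zero mean and is supported in the unit disc, $|\omega|\le2L^{1/2}$, and $\int\|\nabla u\|_{L^\infty}\dif t\le C_*L$;
\item $[\omega(t)]_p\le C_pL^{C_\Gamma/p-1/2}$ for $t\le-1/L$ and $p\ge C_*$;
\item $\partial_1u_1\le-c_*S$ for $|x|\le e^{-N}$ and $-1/S\le t\le0$.
\end{enumerate}
Here $C_p$ depends only on $p$, and $C_\Gamma$ only on $\Gamma$.
\end{thm}

Some remarks on Theorem \ref{thm:main} are in order.
\begin{enumerate}[(i)]
\item For $p_0\le p<\infty$, every datum in $L^2\cap W^{s,p}$ has a unique admissible solution if and only if $s>1+2/p$.
\item The single datum $v^\circ$ belongs to $C^\gamma$ for all $\gamma<1$, and its vorticity belongs to $L^q$ for all $q<\infty$. Moreover, $v^\circ$ is log-Lipschitz, as Yudovich's data are.
\item The solutions can be taken with constant energy, or with strictly decreasing energy. They come from convex integration, and we have no information on their vorticity for $t>0$.
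\item One would like the result for every $1<p<\infty$, and in particular for $H^2$. We do not prove this. The critical spaces increase with $p$, and we need $p$ large in order to absorb the factor $L^{C_\Gamma/p}$ in Theorem \ref{thm:amplifier}. We have not computed $p_0$.
\end{enumerate}

\section{Brief background}

\subsection{Non-uniqueness below the Yudovich class}

Yudovich \cite{Yudovich63,Yudovich95} proved uniqueness for vorticities with $\|\omega\|_{L^q}\le\Theta(q)$ and $\int^\infty\frac{\mathrm{d}q}{q\Theta(q)}=\infty$. Answering a question from \cite{Mengual}, Armegioiu \cite{Armegioiu} showed on the torus that this condition is sharp in the class of admissible solutions. His examples are steady. He also characterized the steady solutions that are unique by an Osgood condition on their increments, which every log-Lipschitz field satisfies.

Non-uniqueness with vorticity in $L^\infty_tL^q$, $q>2$, was obtained by Vishik \cite{Vishik18} with a force. It was recently obtained without force by Choi \cite{Choi}, by Coiculescu \cite{Coiculescu}, and by Hou, Qin, Song, and Zhang \cite{HQSZ1,HQSZ2}. These solutions are much more regular than ours, but the data in \cite{Choi,HQSZ2} are sums of vortex patches with unbounded jumps, and lie in no critical space.

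\subsection{Critical spaces}

Vishik proved global well-posedness in the Besov spaces $B^{1+2/p}_{p,1}$ \cite{Vishik98}, and uniqueness among solutions whose vorticity remains in a class containing bmo \cite{Vishik99}. Bourgain and Li \cite{BourgainLi} showed that a solution can leave $W^{1+2/p,p}$ instantly; see also \cite{ElgindiJeong,Khalil}. The solutions in \cite{BourgainLi,ElgindiJeong} have bounded vorticity, and so they are unique.

\subsection{Strategy}

A vortex of height $M\gg1$ has small seminorm $[\cdot]_p$ if it climbs to that height slowly, over $L\gg M$ scales. We cut its core out of this slope with a vertical and a horizontal shear, and move the piece to a prescribed place with a third shear. Doing so at $N$ scales around the origin produces a strain of order $MN$.

The shears are generated by plane waves of exponentially small vorticity. These are amplified by a linear background flow, which stretches the plane by a factor $e^{CL}$ and undoes the stretching, three times in a row. The background is generated in turn by many weak vortices at larger scales, which we call the \emph{engine}.

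Several ingredients are borrowed. The hyperbolic flow of a vorticity that is odd in both variables is that of Bahouri and Chemin \cite{BahouriChemin} and of Kiselev and \v{S}ver\'ak \cite{KiselevSverak}. Its superposition over many scales comes from \cite{BourgainLi,ElgindiJeong}, and our recursion for the engine is a discrete relative of the leading-order model in \cite{ElgindiKhalil}. The amplification of plane waves by a linear flow goes back to Kelvin, Orr, and Craik and Criminale \cite{CraikCriminale}; see \cite{ABC} for a recent use in three dimensions. The conversion of strain into an energy deficit by a positive Reynolds stress, and the averaging of solutions, appear in \cite{Mengual,Armegioiu}.

\subsection{Organization of the paper}

Section \ref{sec:linear} collects tools for solutions in a linear background. We build the engine in Section \ref{sec:engine} and cut out a core in Section \ref{sec:cut}. Theorem \ref{thm:amplifier} is proved in Section \ref{sec:amplifier}, and Theorem \ref{thm:main} in Section \ref{sec:sub}.

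\section{Solutions in a linear background}\label{sec:linear}

In Sections \ref{sec:linear}--\ref{sec:amplifier} we use the parameters
\[
M=L^{1/2},\qquad m=L^{-2},\qquad \mu=ML,\qquad \delta=L^{-b},\qquad \tau=\delta L^{-12},
\]
where $b\ge1$ is an absolute integer fixed in Section \ref{sec:induction}. Three further constants $B_1,B_2,B_3$ will be fixed in this order. We write $C_0$ for absolute constants, and $C$ for constants that may depend on $b,B_1,B_2,B_3$. The integer $L$ is large in terms of all of them. Time intervals have length at most $1$, and $D_r$ is the disc of radius $r$ about the origin.

Given a continuous traceless matrix $A(t)$, the \emph{background}, consider
\begin{equation}\label{eq:EA}
\partial_t\zeta+(Ax+w)\cdot\nabla\zeta=0,\qquad w=K*\zeta .
\end{equation}
As for $A=0$, data in $C_c^\infty$ prescribed at any time determine a global solution. A \emph{part} of $\zeta$ is a summand transported by its flow. The \emph{mass} of a set is the integral of $|\zeta|$ over it. We recall the standard estimates
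\begin{align}
\|K*\zeta\|_\infty&\le C_0\|\zeta\|_\infty^{1/2}\|\zeta\|_1^{1/2},\label{eq:mass}\\
\|\nabla K*\zeta\|_\infty&\le C_0\alpha\log\big(2+|\operatorname{spt}\zeta|^{1/2}\|\nabla\zeta\|_\infty/\alpha\big)\quad\text{if }|\zeta|\le\alpha.\label{eq:log}
\end{align}

A smooth function has \emph{exponential size} if it is supported in $D_{e^{CL}}$ and its $C^1$ norm is at most $e^{CL}$. Suppose that $\int_I|A|\le CL$ and $|I|\,\|\zeta\|_\infty\le1$. By \eqref{eq:log} and Gr\"onwall's inequality, a solution that has exponential size at one time has it on all of $I$. For each of its parts $\zeta'$ of exponential size,
\begin{equation}\label{eq:Lip}
\|\nabla K*\zeta'\|_\infty\le CL\alpha\qquad\text{if }|\zeta'|\le\alpha,\quad\alpha\ge e^{-CL}.
\end{equation}

\subsection{Stability and nesting}

\begin{lemma}\label{lem:stab}
Let $\zeta$ solve \eqref{eq:EA}, and put $u=Ax+K*\zeta$. Let $\bar\zeta$ be smooth and compactly supported, with constant mean, and suppose that
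\[
\partial_t\bar\zeta+\bar u\cdot\nabla\bar\zeta=\Div\Ec,\qquad\bar u=Ax+K*\bar\zeta .
\]
Assume that $\zeta=\bar\zeta$ at one time, and put $\varepsilon=\int\|\Ec\|_2\dif t$.
\begin{enumerate}[(a)]
\item $\|u-\bar u\|_2\le e^V\varepsilon$, where $V$ is either $\int\|\nabla u\|_\infty\dif t$ or $\int\|\nabla\bar u\|_\infty\dif t$.
\item If $V=\int\|\nabla\bar u\|_\infty\dif t$ and $|\nabla\bar\zeta|\le G$, then $\|\nabla(u-\bar u)\|_\infty\le C_0e^V\varepsilon^{1/3}G^{2/3}$, provided the right-hand side is less than $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $z=u-\bar u=\nabla^\perp\Psi$. Testing the difference of the two equations with $\Psi$ gives
\[
\frac12\frac{\mathrm d}{\mathrm dt}\|z\|_2^2=-\int\Delta\Psi\,\bar u\cdot\nabla\Psi-\int\Ec\cdot\nabla\Psi=\int\nabla\bar u:\nabla\Psi\otimes\nabla\Psi-\int\Ec\cdot\nabla\Psi .
\]
Since $z\cdot\nabla\Psi=0$, we may replace $\bar u$ by $u$. This proves (a).

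The $j$-th Littlewood--Paley block of $\nabla z$ is at most $C_0\min\{4^j\|z\|_2,2^{-j}\|\nabla\operatorname{rot}z\|_\infty\}$. Hence $\|\nabla z\|_\infty\le C_0\|z\|_2^{1/3}\|\nabla\operatorname{rot}z\|_\infty^{2/3}$. As long as $\|\nabla z\|_\infty\le1$ we have $|\nabla\zeta|\le Ge^{V+1}$, and (b) follows by continuity.
\end{proof}

A \emph{layer} for $A$ is a solution of \eqref{eq:EA} of exponential size which is even in $x$, has zero mean, and satisfies $\int\|\nabla w\|_\infty\dif t\le1$.

\begin{lemma}\label{lem:nest}
Let $\omega$ be an even solution of \eqref{eq:EA} with zero background and velocity $u$. Suppose that $|\omega|\le L$, $\int\|\nabla u\|_\infty\dif t\le C_1L$, and $|\nabla\omega|\le G$, where $C_1,G\ge1$. Let $\zeta$ be a layer for $A=\nabla u(t,0)$. Let $d\le e^{-C_2L}/G$, where $C_2$ is large in terms of $C_1$ and of the constant in the size of $\zeta$. Then the solution $\omega^+$ that equals $\omega+\zeta(\cdot/d)$ at the initial time satisfies $|\nabla\omega^+|\le e^{CL}/d$ and
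\begin{gather}
|\nabla u^+(t,0)-A(t)-\nabla w(t,0)|\le e^{-10C_1L},\label{eq:nest1}\\
\|\nabla u^+(t)\|_\infty\le\max\{\|\nabla u(t)\|_\infty,\,|A(t)|+\|\nabla w(t)\|_\infty\}+e^{-L}.\label{eq:nest2}
\end{gather}
\end{lemma}

\begin{proof}
Dilate so that $d=1$. Then $|\nabla\omega|\le\epsilon:=e^{-C_2L}$, so the $C^{1/2}$ seminorms of $\omega$ and $\nabla u$ are at most $C_0(L\epsilon)^{1/2}$. Also $u(t,0)=0$, and $|w|\le e^{CL}(1+|x|)^{-2}$ because $\zeta$ has zero mean. The function $\omega+\zeta$ has the residual
\[
\Ec=(\omega-\omega(t,0))\,w+\zeta\,(u-Ax),\qquad\|\Ec\|_2\le e^{CL}\epsilon^{1/2}.
\]
Lemma \ref{lem:stab}(b) gives $\|\nabla(u^+-u-w)\|_\infty\le e^{-10C_1L}$. For \eqref{eq:nest2}, note that $|\nabla u-A|\le C_0L\epsilon^{1/4}$ if $|x|\le\epsilon^{-1/2}$, and $|\nabla w|\le e^{CL}\epsilon$ otherwise. The bound on $\nabla\omega^+$ follows by transport.
\end{proof}

We call this operation \emph{nesting}. When we iterate it, we take $d=e^{-C_2L}/G$ with the current bound $G$, unless stated otherwise. Each layer then increases $\log G$ by at most $CL$. By enlarging $C_2$, we can separate consecutive layers in scale by any prescribed factor $e^{CL}$.

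\subsection{Moving coordinates}

Let $\Sigma=\frac12\operatorname{diag}(1,-1)$. A \emph{frame} is a solution of $\dot g=Ag$ of the form
\[
g=\Theta e^{\psi\Sigma},\qquad\det\Theta=1,\quad|\Theta-I|\le\tfrac1{10},\quad|\psi|\le CL,\quad|\dot\psi|\le L^C .
\]
We put $\lambda=e^\psi$. In the coordinates $a=g^{-1}x$ the vorticity is transported by $W=K^g*\zeta$, where
\begin{equation}\label{eq:kernel}
K^g(a)=g^{-1}K(ga)=\frac1{2\pi}\nabla^\perp\log|ga|,\qquad|K^g_1|+\lambda^{-1}|K_2^g|\le\frac{C_0}{\lambda|a_1|+|a_2|}.
\end{equation}
Let $\mathcal S$ be any rectangle of width $r\ge e^{-CL}$ and height at most $e^{CL}$, and let $\mathcal Q$ be any square of side $r>0$, both parallel to the axes. Integrating \eqref{eq:kernel} gives
\begin{equation}\label{eq:box}
\int_{\mathcal S}\big(|K_1^g|+\lambda^{-1}|K^g_2|\big)\dif a\le CLr,\qquad\int_{\mathcal Q}|K^g|\dif a\le CLr .
\end{equation}
The estimate \eqref{eq:mass} becomes
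\begin{equation}\label{eq:massg}
\lambda^{1/2}|W_1|+\lambda^{-1/2}|W_2|\le C_0\|\zeta\|_\infty^{1/2}\|\zeta\|_1^{1/2}.
\end{equation}

The next lemma says that particles of very small total mass cannot disturb many others.

\begin{lemma}\label{lem:most}
Let $\zeta^b$ be a part of a solution on an interval of length at most $\tau$, with $|\zeta^b|\le2M$, and put $W^b=K^g*\zeta^b$. Let $G_i$ be at most $CL$ disjoint sets of its particles, and let $r_i>0$. Call a particle of $G_i$ \emph{good} as long as the time integral of $|W^b|$ along its path is at most $\delta r_i$, and \emph{bad} afterwards. Fix an \emph{exceptional} set of particles outside the $G_i$, of mass at most $\kappa$. Assume that at each time:
\begin{enumerate}[(1)]
\item the good particles of $G_i$ lie in a square of side $Cr_i$;
\item the particles of $\zeta^b$ that are neither bad nor exceptional induce a velocity of at most $CML^2r_i$ on the good particles of $G_i$.
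\end{enumerate}
Then the mass of the bad particles never exceeds $\kappa$.
\end{lemma}

\begin{proof}
Let $\kappa'$ be the final mass of the bad particles. By (2), a bad particle of $G_i$ has received at least $\delta r_i/2$ from the bad and exceptional particles while it was still good. We integrate over these particles, using (1), \eqref{eq:box} and the preservation of area:
\[
\kappa'\le2M\sum_i\frac{2}{\delta r_i}\,\tau\,CLr_i\,(\kappa+\kappa')\le\tfrac12(\kappa+\kappa').\qedhere
\]
\end{proof}

\subsection{Kelvin waves}

Computing the integral of a rational function, we find $\mathrm{p.v.}\int K_2^g\dif a_2=\frac12|ge_2|^{-2}\operatorname{sgn}a_1$. The vorticity $\alpha f'(a_1)$ therefore induces the shear $\alpha|ge_2|^{-2}f(a_1)e_2$, and $|ge_2|^{-2}$ is comparable to $\lambda$.

Given a frame on an interval $I$ with $L^{-C}\le|I|\le\tau$, put
\[
\lambda_*=\max_I\lambda,\qquad\alpha=\Big(\int_I|ge_2|^{-2}\dif t\Big)^{-1},\qquad\theta(t)=\alpha|ge_2|^{-2}.
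\]
Thus $\int_I\theta=1$. Since $|\dot\psi|\le L^C$, we have $\alpha\le L^C/\lambda_*$ and $\theta\le L^C\lambda/\lambda_*$.

\begin{lemma}\label{lem:wave}
Let $Z\ge e^L$, $1\le r\le Z$ and $\lambda_*\ge Z^{200}$. Let $f\in C_c^\infty([-Z,Z])$ satisfy $|f|\le r$ and $\|f\|_{C^2}\le Z$. At the initial time, and in the coordinates $a$, let $\zeta^b$ be supported in $D_r$ with $|\zeta^b|\le2M$. There is an even cutoff $\chi$, depending only on $\lambda_*$, such that the \emph{wave} $\zeta^c=\alpha f'(a_1)\chi(a_2)$ has exponential size and satisfies
\begin{equation}\label{eq:wavesize}
\|\zeta^c\|_\infty\le\lambda_*^{-9/10},\qquad\|\zeta^c\|_1\le\lambda_*^{1/8}.
\end{equation}
In the solution with datum $\zeta^b+\zeta^c$, the first part stays in $D_{3r}$, the second stays in $\{|a_1|\le2Z,\ |a_2|\ge\frac12\lambda_*^{1/2}\}$, and
\begin{equation}\label{eq:shear}
|K^g*\zeta^c-\theta(t)f(a_1)e_2|\le\lambda_*^{-1/20}\qquad\text{on }D_{4Z}.
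\end{equation}
The same holds with the axes exchanged and $\lambda$ replaced by $1/\lambda$.
\end{lemma}

\begin{proof}
Let $h=\lambda_*^{1/2}$ and $h'=\lambda_*^{11/10}$. Take $0\le\chi\le1$ supported in $h\le|a_2|\le2h'$, equal to $1$ on $2h\le|a_2|\le h'$, with $|\chi'|\le C_0/h$. Since $\alpha\le Z/\lambda_*$, we get \eqref{eq:wavesize}.

Assume that, up to some time, $\zeta^b$ is in $D_{3r}$ and the particles of the wave have moved by at most $Z^3/h$ horizontally and $Z^4$ vertically. Write $W^b,W^c$ for the two velocities. By \eqref{eq:box},
\[
|W^b|\le CMLr,\qquad|W_1^c|\le CLZ^3/\lambda_*,\qquad|W_2^c|\le CLZ^3 .
\]
On the wave, \eqref{eq:kernel} gives $|W_1^b|\le CMZ^2/h$. These bounds improve the assumption on the wave, and they give the first component of \eqref{eq:shear}.

In the second component there are three errors.
\begin{itemize}
\item The wave differs from its initial value by at most $CZ^6/(\lambda_*h)$. By \eqref{eq:box}, this contributes at most $Z^8/h$.
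\item The gap $|a_2|\le2h$ contributes at most $CLhZ^2/\lambda_*$.
\item In the region $|a_2|\ge h'$ we integrate by parts in $a_1$ and use $|\partial_1K_2^g|\le C_0\lambda^2/a_2^2$. This region contributes at most $CZ^3\lambda_*/h'$.
\end{itemize}
This proves \eqref{eq:shear}. Consequently the particles of $\zeta^b$ move by less than $3r/2$, and a continuity argument concludes the proof. The last assertion follows by a rotation.
\end{proof}

By \eqref{eq:wavesize} and \eqref{eq:mass}, the $L^2$ norm of a wave and the maximum of $K*\zeta^c$ are at most $\lambda_*^{-1/3}$, also after transport by any area-preserving map. We shall also need a wave that produces a linear shear at the origin.

\begin{lemma}\label{lem:long}
Let $\dot g=Ag$, with $\det g=1$, $|g|+|A|\le e^{CL}$ and $\int|A|\le CL$. Let $|\alpha|\le e^{-L}$, and let $C'\ge1$ be a constant. Then there is a layer for $A$ with $|\zeta|\le C_0e^{-L}$ and
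\[
\big|\nabla w(t,0)-\alpha|ge_2|^{-2}\,g\,(e_2\otimes e_1)\,g^{-1}\big|\le e^{-C'L}.
\]
\end{lemma}

\begin{proof}
Fix even functions $P,\chi\in C_c^\infty(\R)$ with $P(s)=s^2/2$ and $\chi=1$ near $0$. Let $\Psi=\alpha|ge_2|^{-2}P(a_1)\chi_R(a_2)$, where $\chi_R=\chi(\cdot/R)$. Then
\[
\bar\zeta:=\Delta_x\Psi=\alpha P''\chi_R+\Div_aU,
\]
where $U$ and its derivatives are $O(e^{CL}/R)$. In $\partial_t\bar\zeta+\Div_a(\bar\zeta\nabla^\perp_a\Psi)$, the only flux that is not $O(e^{CL}/R)$ gives a multiple of $\partial_2(P'P''\chi_R^2)$. This equals $\partial_1(\frac12P'^2\partial_2\chi_R^2)$, whose flux is $O(1/R)$. Hence the residual satisfies $\|\Ec\|_2\le e^{CL}R^{-1/2}$. Take $R=e^{C''L}$ with $C''$ large, and apply Lemma \ref{lem:stab}(b).
\end{proof}

\section{The engine}\label{sec:engine}

In this section all vorticities are odd in $x_1$ and in $x_2$, and the time interval is $[-1,0]$. We then have $\nabla u(t,0)=\dot\phi\,\Sigma$, with
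\[
\dot\phi=\frac8\pi\int_{x_1,x_2>0}\frac{x_1x_2}{|x|^4}\,\omega\dif x .
\]
For $\ell\ge2$, let $\Rc=[1,2]\times[1,2e^\ell]$. With $\lambda=e^\psi$, define
\[
F(\psi):=\frac8\pi\int_\Rc\frac{a_1a_2\dif a}{(\lambda a_1^2+a_2^2/\lambda)^2}=\frac8\pi\int_1^2\frac{\mathrm da_1}{a_1}\int_{1/(\lambda a_1)}^{2e^\ell/(\lambda a_1)}\frac{s\dif s}{(1+s^2)^2}.
\]
Then $F\le1$, and $F\ge c_0$ on $[-1,\ell]$, with $c_0>0$ independent of $\ell$. We fix $\ell=1+8/c_0$. Now $F(\psi)$ is comparable to $e^{-2|\psi|}$, with absolute constants.

We shall use two elementary properties of the seminorm, besides its invariance under dilations. If the $f_i$ have disjoint supports, and $X$ preserves area, then
\begin{equation}\label{eq:semi}
\Big[\sum f_i\Big]_p^p\le2^p\sum[f_i]_p^p,\qquad[f\circ X]_p^p\le\operatorname{Lip}(X)^4[f]_p^p .
\end{equation}
The first holds because at most two terms contribute to each difference.

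\subsection{Weak layers}

Fix a smooth function with values between $0$ and $\one_\Rc$, sufficiently close to $\one_\Rc$ in $L^1$, and extend it oddly in both variables. Given $\phi$ and a \emph{level} $c$ with $|\phi(-1)-c|\le C\log L$, take $\pm m$ times this function as the datum at $t=-1$, in the frame $e^{(\phi-c)\Sigma}$. We call the solution a \emph{weak layer}.

By \eqref{eq:box}, its particles move by at most $CmL=C/L$ in this frame. Hence nesting it replaces $\phi$ by a function $\phi^+$ with
\begin{equation}\label{eq:weak}
\tfrac12mF(\phi-c)\le\pm(\dot\phi^+-\dot\phi)\le2mF(\phi-c).
\end{equation}
The error in \eqref{eq:nest1} is absorbed here because $|\phi-c|\le3C_1L$.

We use \eqref{eq:weak} in two ways. In the first, all the layers are active at $t=0$.

\begin{lemma}\label{lem:ladder}
On $[-\sigma,0]$, let $\psi_j(0)=0$, $|\psi_0|\le1$, and $\frac12\nu F(\psi_j)\le\dot\psi_j-\dot\psi_{j+1}\le2\nu F(\psi_j)$. Then
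\[
e^{\psi_0-\psi_j}\le C_0(1+\nu j|t|)^{-2}.
\]
\end{lemma}

\begin{proof}
The sequence $\psi_j(t)$ is increasing in $j$. Let $i$ be the number of indices $i'<j$ with $\psi_{i'}(t)\le\ell$. Then $\dot\psi_0-\dot\psi_j\ge c_0\nu i/2$. If $i<j$, then $\ell<\psi_i(t)\le1+2\nu i|t|$. Therefore $\dot\psi_0-\dot\psi_j\ge\min\{c_0\nu j/2,\,2/|t|\}$, and we integrate.
\end{proof}

In the second, the layers stay almost inactive until a prescribed time, and then produce a large jump.

\begin{lemma}\label{lem:jump}
Let $L^{-C}\le\tau'\le1/2$ and $1\le\Lambda\le CL$. Suppose that $|\phi(t)-\phi(-1)|\le\kappa\log(L/|t|)$ for $t\le-\tau'/2$. For either sign, by nesting at most $(L/\tau')^{\kappa'}$ weak layers we can replace $\phi$ by $\phi\pm\Phi$, where $\Phi$ is increasing, $\Phi(-1)=0$, and
\[
\Lambda\le\Phi(0)\le\Lambda+1,\qquad\Phi(t)\le\kappa'\log(L/|t|)\quad\text{for }t\le-\tau'.
\]
The constant $\kappa'$ depends only on $\kappa$.
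\end{lemma}

\begin{proof}
The two signs are symmetric, so take $+$ and $\phi(-1)=0$. Let $\kappa_1$ be large in terms of $\kappa$. We nest layers at the common level $c=(\kappa_1+2\kappa+1)\log(L/\tau')$, obtaining functions $\phi+\Phi_j$, and stop as soon as $\Phi_j(0)\ge\Lambda$.

Fix $\sigma\in[\tau',1]$. Put $h=\kappa_1\log(L/\sigma)$, $o=2\kappa\log(L/\sigma)$ and $\sigma'=\sigma/L^2$. We claim that for $-1+\sigma'\le t\le-\sigma/2$,
\begin{equation}\label{eq:ignite}
\Phi_j(t)\ge h\quad\Longrightarrow\quad\Phi_j(t)-\Phi_j(t-\sigma')\ge1 .
\end{equation}
The increments grow with $j$, so we may assume that $j$ is the first index with $\Phi_j(t)\ge h$. Then $\phi+\Phi_i\le c$ on $[-1,t]$ for all $i\le j$. Set
\[
y_i(s)=\int_{-1}^se^{2(\phi+\Phi_i)},\qquad Y_i=\Phi_{i+1}-\Phi_i\le2m .
\]
By \eqref{eq:weak}, $\dot Y_i$ is comparable to $me^{-2c}\dot y_i$ on $[-1,t]$. Hence there is an absolute $\vartheta\in(0,1)$ such that $Y_i(s)\le(1-\vartheta)Y_i(t)$ whenever $y_i(s)\le y_i(t)/2$. It follows that
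\[
y_{i+1}(t)=\int_{-1}^te^{2Y_i}\dif y_i\le y_i(t)\,\frac{e^{2Y_i(t)}+e^{2(1-\vartheta)Y_i(t)}}2\le y_i(t)\,e^{(2-\vartheta/2)Y_i(t)}.
\]
Thus $y_j(t)\le e^{2o+(2-\vartheta/2)\Phi_j(t)}$. If the conclusion of \eqref{eq:ignite} failed, we would also have $y_j(t)\ge\sigma'e^{2\Phi_j(t)-2-2o}$. These two bounds give $\vartheta h/2\le4o+2+\log(1/\sigma')$, which is false for large $\kappa_1$. This proves \eqref{eq:ignite}.

If $\Phi_j(-\sigma)\ge h$, then \eqref{eq:ignite} gives $\Phi_j(0)\ge L^2/2-1>\Lambda+1$, which is impossible. So $\Phi_j(-\sigma)<h$ for all $j$ and $\sigma$. Finally, each layer adds at least $me^{-4c}/C_0$ to $\Phi_j(-1/2)$. This bounds the number of layers.
\end{proof}

\subsection{Three excursions}

We call a function \emph{almost increasing} if it is the sum of an increasing function and a function of total variation at most $C\log L$. \emph{Almost decreasing} is defined in the same way.

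\begin{prop}\label{prop:engine}
There are an integer power $J_0\ge L^4$ of $L$ and a constant $B_0$, both determined by $b$, with the following property. Let $B_1\ge B_0$ and $B_2,B_3\ge1$, and put $S_0=mJ_0$. Then there is an Euler solution $\omega^e$ on $[-1,0]$, supported in $D_{e^{-L}}$, with $\nabla u^e(t,0)=\dot\phi\,\Sigma$ and $\phi(0)=0$. There are also times $-\tau\le s_0<t_1<t_2<t_3\le-1/S_0$ such that:
\begin{enumerate}[label=\textup{(E\arabic*)}]
\item $|\omega^e|\le m$, $|\nabla\omega^e|\le e^{CJ_0L}$, $|\dot\phi|\le4S_0$, and $[\omega^e(s_0)]_p\le C_pL^{C/p}m$ for $p>2$.
\item $\int_{-1}^0\|\nabla u^e\|_\infty\le CL$ and $\int_{-1}^{s_0}\|\nabla u^e\|_\infty\le C\log L$.
\item $\phi$ is almost increasing on $[s_0,t_1]$ and on $[t_2,t_3]$, and almost decreasing on $[t_1,t_2]$. Up to errors $O(\log L)$, its values at $t_1,t_2,t_3$ are $B_1L$, $-B_2L$, $B_3L$. Moreover $L\le\phi(s_0)\le B_1L/2$, and $\phi\ge\phi(s_0)$ on $[s_0,t_1]$.
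\item If $t_1\le s\le t\le t_2$ and $\phi(s),\phi(t)\in[\phi(s_0),\phi(s_0)+15L]$, then $\phi(t)\le\phi(s)+2\log L$.
\item On $[t_3,0]$, $\phi$ is the sum of a decreasing function and a function of total variation at most $1$, and $e^{-\phi}\le C_0(1+S_0|t|)^{-2}$.
\end{enumerate}
\end{prop}

\begin{proof}
Start from $\omega=0$. Nest $J_0$ weak layers of negative sign, each at the level that the current function $\phi$ has at $t=0$. They contribute a term $-\Phi_5$ to $\phi$, with $\Phi_5(-1)=0$. By Lemma \ref{lem:ladder},
\[
e^{\Phi_5(t)-\Phi_5(0)}\le C_0(1+S_0|t|)^{-2},\qquad\dot\Phi_5\le C_0m\sum_{j<J_0}(1+mj|t|)^{-4}\le C_0\min\{S_0,1/|t|\}.
\]
The last bound also holds at the intermediate steps, so all the levels used are allowed.

Next apply Lemma \ref{lem:jump} four times, for $i=4,3,2,1$ in this order, with parameters $\tau_i$, $\Lambda_i$ and sign $(-1)^{i+1}$. This gives
\[
\phi=\Phi_1-\Phi_2+\Phi_3-\Phi_4-\Phi_5+\text{const}.
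\]
If $\tau_{i+1}\le\tau_i/2$, the constants $\kappa'$ are bounded by an absolute integer $k_1$. We may therefore fix in advance
\[
\tau_1=\tau,\qquad\tau_{i+1}=(\tau_i/L)^{k_1},\qquad J_0=L^4/\tau_5 .
\]
For $i\le4$, the $i$-th group has at most $1/\tau_{i+1}$ layers. Hence $\Phi_i\le C_0\log(L/\tau_i)$ before time $-\tau_i$, and $\Phi_i$ varies by at most $2m$ after time $-\tau_{i+1}$.

Put $t_i=-\tau_{i+1}$, $\Lambda_4=B_3L$, $\Lambda_3=(B_2+B_3)L$ and $\Lambda_2=(B_1+B_2)L$. To choose $\Lambda_1$, let $k_0$ be an integer determined by $b$ such that $\Phi_3(t_2)\le k_0\log L$, and put $B_0=100k_0$. Consider the intervals
\[
I_l=\{t\in[t_1,t_2]:\ 20lL\le B_1L-\Phi_2(t)\le20(l+1)L\},\qquad1\le l\le k_0 .
\]
On one of them $\Phi_3$ increases by at most $\log L$. For that $l$ take $\Lambda_1=(B_1-20l-1)L$.

Let $s_0$ be a minimum point of $\phi$ on $[-\tau_1,t_1]$. Then $\Phi_1(s_0)\le C\log L$ and $\phi(s_0)=(20l+1)L+O(\log L)$. The times $s,t$ in (E4) therefore lie in $I_l$, which proves (E4). Properties (E3) and (E5) are now clear.

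At every step, \eqref{eq:nest2} and \eqref{eq:Lip} give $\|\nabla u\|_\infty\le1+\sum_i\dot\Phi_i$. This justifies the nesting with a fixed $C_1$ and proves (E2). There are at most $2J_0$ layers. At $t=-1$ they have disjoint supports, and each is a fixed profile composed with a linear map of distortion at most $L^C$. Hence (E1) follows from \eqref{eq:semi} and (E2).
\end{proof}

\section{Cutting out a core}\label{sec:cut}

Let $\rho=e^{-L}$ and $\beta(x)=M\chi(L^{-1}\log(1/|x|))$. Here $\chi$ is smooth and nondecreasing, vanishes on $(-\infty,0]$, and equals $1$ on $[1,\infty)$. Then $\beta$ is supported in $\overline{D_1}$, equals $M$ on the \emph{core} $D_\rho$, and for $p>2$ satisfies
\begin{equation}\label{eq:beta}
|\nabla\beta|\le\frac{C_0M}{L(\rho+|x|)},\qquad[\beta]_p^p\le C_pL\,(M/L)^p .
\end{equation}
The second bound follows from $|\beta(x)-\beta(y)|\le C_0ML^{-1}|\log(|x|/|y|)|$ in logarithmic polar coordinates.

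The aim of this section is the following result. The background is the one given by Proposition \ref{prop:engine}.

\begin{prop}\label{prop:cut}
Let $B_1$ be large, and then $B_2$ large. Let $|\phi_*|\le C\log L$, and let $s_2$ be the first time after $t_2$ at which $\phi=\phi_*$. Then there is a solution $\zeta$ of \eqref{eq:EA} on $[s_0,s_2]$, with $A=\dot\phi\,\Sigma$, such that:
\begin{enumerate}[(a)]
\item $\zeta$ has exponential size, with a constant independent of $B_3$;
\item $\zeta(s_0)$ differs by at most $e^{-L}$ from a dilated and translated copy of $\beta$;
\item at time $s_2$ there is a set $G$ in the $C_0\delta$-neighborhood of $\Rc$ such that
\[
0\le\zeta\le M\text{ on }G,\qquad\int_G\zeta\ge(1-C_0\delta)M|\Rc|,\qquad\int_{\R^2\setminus G}\frac{|\zeta|}{1+|x_1|}\dif x\le e^{-100L}.
\]
\end{enumerate}
\end{prop}

Let $s_1$ be the last time before $t_2$ at which $\phi=\phi_*$. We cut vertically on $[s_0,s_1]$ and horizontally on $[s_1,s_2]$.

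\subsection{The vertical cut}

We work on $[s_0,s_1]$ in the frame $e^{(\phi-\phi(s_0))\Sigma}$, and fix $B_1=\max\{B_0,10^4\}$. Put
\[
h=\rho^{-5},\qquad Q=\rho^{-10},\qquad q=L^2Q,\qquad n=ML^2,\qquad\epsilon=n\tau\le\delta L^{-9}.
\]
We want to keep the strip $|a_1|\le\rho^2$ in place, and send the rest of $\beta$ to the heights $\pm h$. The strip shears itself by much more than the size of the core. We compensate for this by a fixed point argument.

\begin{lemma}\label{lem:vertical}
There is a wave $\zeta^c$ as in Lemma \ref{lem:wave}, with $Z=\rho^{-23}$, such that the solution with $\zeta^b(s_0)=\beta$ satisfies, at time $s_1$,
\begin{gather}
\operatorname{spt}\zeta^b\subset\{|a_1|\le(1+3\delta)\rho^2\}\cup\{|a_1|\le h/8\le|a_2|\},\label{eq:v1}\\
\zeta^b=M\quad\text{on}\quad\{|a_1|\le(1-2\delta)\rho^2,\ |a_2|\le\rho/8\}.\label{eq:v2}
\end{gather}
\end{lemma}

\begin{proof}
Let $f_0\in C_c^\infty([-4,4])$ be odd, equal to $0$ on $[0,\rho^2]$ and to $h$ on $[(1+\delta)\rho^2,3]$, with $|f_0|\le h$ and $\|f_0\|_{C^2}\le Q/2$. Let $\mathcal C$ be the set of odd $Q$-Lipschitz functions $\gamma$ on $[-1,1]$ with $|\gamma|\le h/10$. For $\gamma\in\mathcal C$ put
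\[
f=f_0-\chi_0\,(\gamma*\varphi).
\]
Here $\varphi$ is an even mollifier at scale $\rho^{12}$, and $\chi_0$ is an even cutoff, equal to $1$ on $[-\frac14,\frac14]$ and supported in $[-\frac12,\frac12]$. Then $|f'|\le2Q$, and Lemma \ref{lem:wave} applies with $r=2h$.

The resulting solution is even. Let $X$ be its flow in the coordinates $a$. By \eqref{eq:box} and \eqref{eq:Lip},
\begin{equation}\label{eq:DW}
|W^b|\le nh,\qquad|\partial_1W_1|+|\partial_2W_2|+\lambda|\partial_2W_1|+\lambda^{-1}|\partial_1W_2|\le n,\qquad|\partial_1W_2^c|\le CLQ\theta .
\end{equation}
The middle bound also holds for $W^b$. Let $t^-$ be the last time before $t_1$ with $\lambda=q$. Let $t^+$ and $t^0$ be the first times after $t_1$ with $\lambda=q$ and $\lambda=1$, respectively. By (E3), $\lambda\le L^Cq$ outside $[t^-,t^+]$, so $\theta\le\lambda_*^{-1/2}$ there.

\emph{Step 1: derivatives up to time $t^+$.} Suppose that $Y=X^{-1}$ satisfies $\partial_2Y_2\ge\frac12$ and $|\partial_1Y|\le P$, where $P\ge1$. By \eqref{eq:beta}, $\int|\partial_1\zeta^b|\dif a_2\le C_0MP$ on every vertical line. In $K_2^g*\partial_1\zeta^b$ we use $|K_2^g|\le C_0/|a_1|$ for $|a_1|\ge e^{-C'L}$. The remaining region contributes at most $1$ if $C'$ is large. Hence
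\begin{equation}\label{eq:BV}
|\partial_1W_2^b|\le CMLP .
\end{equation}

On $[s_0,t^-]$ we have $\lambda\ge1$. As long as $|\nabla X-I|\le\frac1{10}$, \eqref{eq:BV} holds with $P=2$. Then \eqref{eq:DW} gives $\int\|\nabla W\|_\infty\le C\epsilon$. By continuity, $|\nabla X-I|\le C\epsilon$ on this interval.

On $[t^-,t^+]$, let $U$ be the derivative of the flow starting from $t^-$, and let $\tilde U=\operatorname{diag}(1,1/q)\,U\operatorname{diag}(1,q)$. As long as $|\tilde U-I|\le\frac1{10}$, \eqref{eq:BV} holds with $P=q$. Since $\lambda\ge q$, the coefficients of the equation for $\tilde U$ have time integral at most $C\epsilon+CLQ/q\le C/L$. Hence $|\tilde U-I|\le C/L$ throughout. In particular, up to time $t^+$,
\begin{equation}\label{eq:DX}
\partial_1X_1\ge\tfrac12,\quad|\nabla X_1|\le2,\quad|\partial_1X_2|\le q,\quad|\partial_2Y|\le2,\quad|\partial_1W_2^b|\le nq .
\end{equation}

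\emph{Step 2: derivatives on $[t^+,t^0]$.} Let $\bar\lambda(t)=\max_{[t,t^0]}\lambda$. This function is nonincreasing, and $\lambda\le\bar\lambda\le L^2\lambda$ by (E4). For a vector $\xi$ transported by the flow, put $\mathcal N=\bar\lambda|\xi_1|+|\xi_2|$. By \eqref{eq:DW}, $\dot{\mathcal N}\le2nL^2\mathcal N$ and $|\dot\xi_2|\le n\mathcal N$. Therefore
\begin{equation}\label{eq:cone}
\mathcal N(t)\le2\mathcal N(t^+),\qquad|\xi_2(t)-\xi_2(t^+)|\le2\epsilon\,\mathcal N(t^+).
\end{equation}

\emph{Step 3: the fixed point.} By \eqref{eq:DX}, there is a unique trajectory $P_y(t)$ that starts on the horizontal axis and has abscissa $y$ at time $t_1$. Define
\[
\tilde\gamma(y)=\int_{s_0}^{t^0}W_2^b(t,P_y(t))\dif t .
\]
This function is odd, and $|\tilde\gamma|\le\epsilon h$. Applying \eqref{eq:DX} and \eqref{eq:cone} to $\xi=\partial_yP_y$ gives $|\tilde\gamma'|\le C\epsilon L^2q\le Q$. Thus $\gamma\mapsto\tilde\gamma$ is a continuous map of the compact convex set $\mathcal C\subset C([-1,1])$ into itself. By Schauder's theorem we can fix $\gamma$ with $\tilde\gamma=\gamma$.

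Consider a particle of $\zeta^b$ with abscissa $y$ at time $t_1$; then $|y|\le2$. By \eqref{eq:massg}, \eqref{eq:shear} and (E3),
\begin{equation}\label{eq:frozen}
|X_1(t)-y|\le L^C\lambda(t)^{-1/2}+\lambda_*^{-1/20}.
\end{equation}
Also $\int\theta\lambda^{-1/2}\le L^C\lambda_*^{-1/2}$. So at all times $t\ge t^+$, the vertical displacement due to the wave is $f(y)+O(\rho^2)$. For $|y|\le\rho^2$ we have $|f(y)+\gamma(y)|\le Q\rho^{12}=\rho^2$. Hence
\begin{equation}\label{eq:flat}
|P_y(t^0)\cdot e_2|\le C\rho^2\qquad\text{for }|y|\le\rho^2 .
\end{equation}

\emph{Step 4: the support.} Let $z$ be the height of a particle of $\zeta^b$ at time $t^+$. If $|z|\le h/2$, then $|y|\le(1+\delta)\rho^2$ by Step 3. By \eqref{eq:frozen}, $|X_1(t^+)-y|\le\delta\rho^2$. After $t^+$ the height changes by at most $2\epsilon h\le h/L^2$. We claim that after $t^+$ the abscissa changes by at most $\delta d(z)$, where
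\[
d(z)=\rho^2\exp\big(L^2(|z|/h-\tfrac14)_+\big).
\]

Suppose this holds for all particles up to some time, and fix one of them. The particles with $|z'-z|\le3h/L^2$ lie in a vertical strip of width $C_0d(z)$. All others are at vertical distance at least $h/L^2$ from the fixed one, and have total mass at most $C_0M$. By \eqref{eq:box} and \eqref{eq:kernel}, at the fixed particle
\begin{equation}\label{eq:tol}
|W_1^b|+\lambda^{-1}|W_2^b|\le CMLd(z)+CML^2/h\le nd(z).
\end{equation}
The claim follows by continuity. Since all particles also have $|X_1|\le2+\epsilon h$, we obtain \eqref{eq:v1}.

\emph{Step 5: the core.} Consider the points $P_y(t^+)+se_2$ with $|y|\le\rho^2$ and $|s|\le\rho/4$. By \eqref{eq:DX} they come from the core, and by Step 3 they have $|z|\le h/4$. By Step 4, their abscissa at time $s_1$ is within $2\delta\rho^2$ of $y$.

By \eqref{eq:flat} and \eqref{eq:cone}, their height at time $t^0$ is $s+O(\epsilon\rho)$. After $t^0$ we have $\lambda\le L^C$, so by \eqref{eq:tol} the height changes by at most $L^C\rho^2$. By the Poincar\'e--Miranda theorem, these points cover the rectangle in \eqref{eq:v2} at time $s_1$.
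\end{proof}

\subsection{The horizontal cut}

\begin{proof}[Proof of Proposition \ref{prop:cut}]
Pass to the frame $e^{(\phi-\phi_*)\Sigma}$, in which $\lambda\le1$ on $[s_1,s_2]$. Dilate the solution of Lemma \ref{lem:vertical} so that the strip has unit width. The new coordinates are $(2\rho^2)^{-1}(a_1,e^{\phi(s_0)-\phi_*}a_2)$.

From now on $\zeta^b$ denotes this whole solution, including its wave. By \eqref{eq:v1}, \eqref{eq:v2} and Lemma \ref{lem:wave}, at time $s_1$:
\begin{itemize}
\item $\zeta^b$ is supported in $\{|a_1|\le1+|a_2|\}$, and the mass of $\{|a_2|\le s\}$ is at most $C_0Ms$ for all $s$;
\item for $|a_2|\le e^L/16$ we have $M\one_{\{|a_1|\le1/2-\delta\}}\le\zeta^b\le M\one_{\{|a_1|\le1/2+2\delta\}}$.
\end{itemize}

Let $Z_1=e^{CL}\ge e^{100L}$ bound the radius of the support, the $C^1$ norm, and $\exp\int_{s_0}^{s_1}(|A|+\|\nabla w\|_\infty)$. Its exponent depends only on $B_1$. Put $r=Z_1^5$ and $h_0=e^\ell-\frac12$. Choose $f$ with $0\le f\le r$ and
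\[
f=0\ \text{ for }|a_2|\le h_0,\qquad f=r\ \text{ for }h_0+r^{-2}\le|a_2|\le4r .
\]
If $B_2$ is large, the horizontal version of Lemma \ref{lem:wave} applies on $[s_1,s_2]$, with $Z=r^6$ and $\lambda_*=\max(1/\lambda)$. Let $\zeta$ be the solution on $[s_0,s_2]$ that equals $\zeta^b+\zeta^c$ at time $s_1$.

On $[s_0,s_1]$, compare $\zeta$ with the sum of the previous solution and of the new wave transported by $Ax$. The residual is $\zeta^c(w^b+w^c)+\zeta^bw^c$, whose $L^2$ norm is at most $Z_1^{C_0}\lambda_*^{-1/3}$. For large $B_2$, Lemma \ref{lem:stab}(b) gives (b). Property (a) is clear.

Call a particle of $\zeta^b$ \emph{kept} if $|X_2(t_2)|\le h_0-r^{-2}$, \emph{removed} if $|X_2(t_2)|\ge h_0+2r^{-2}$, and exceptional otherwise. Since $\zeta^b$ stays in $D_{3r}$, the exceptional mass is at most $C_0M/r$.

As in \eqref{eq:frozen}, $|X_2(t)-X_2(t_2)|\le r^{-2}$ whenever $1/\lambda(t)\ge\lambda_*^{1/2}$. At all other times $\theta\le L^C\lambda_*^{-1/2}$. Hence, up to errors much smaller than $\delta$, the wave leaves the kept particles at rest and translates the removed ones by $r\big(\int_{s_1}^t\theta\big)e_1$.

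We apply Lemma \ref{lem:most} with $r_i=2^i$ to the sets of kept, and of removed, particles with $2^i\le1+|X_2(s_1)|<2^{i+1}$. Condition (1) has just been checked. For (2), the sets with $|i'-i|\le2$ contribute at most $CML2^i$, by \eqref{eq:box}. The good particles of any other set are at vertical distance at least $2^{i'}/C_0$, and have mass at most $C_0M2^{i'}$. Since $\lambda\le1$, each such set contributes at most $C_0M$ by \eqref{eq:kernel}. So the bad mass is at most $C_0M/r$.

Let $G$ be the set of good kept particles at time $s_2$. It has the first two properties in (c), relative to the rectangle $[-\frac12,\frac12]\times[-h_0,h_0]$. The good removed particles have $a_1\ge r/2$ and mass at most $C_0MZ_1^2$. The wave has $|a_1|\ge\frac12\lambda_*^{1/2}$ and mass at most $\lambda_*^{1/8}$. This gives the third property. Finally, \eqref{eq:EA} is invariant under translation by a trajectory of $Ax$, so we can move the rectangle onto $\Rc$.
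\end{proof}

\section{Generation of large strain}\label{sec:amplifier}

\subsection{The induction}\label{sec:induction}

Let $J=LJ_0$. Starting from the engine, we nest $J$ pairs of layers on the interval $[s_0,0]$. Their intended effect is described by the functions
\[
\psi_0=\phi,\qquad\dot\psi_{j+1}=\dot\psi_j-\mu F(\psi_j)\one_{[t_3,0]},\qquad\psi_{j+1}(0)=0 .
\]
Each $\psi_j$ is decreasing on $[t_3,0]$, up to a function of total variation at most $1$. We apply Lemma \ref{lem:ladder} with $\sigma=1/(4S_0)$, and use (E5) and the monotonicity of $\psi_j-\psi_0$. On $[t_3,0]$ this gives
\[
e^{-\psi_j}\le C_0(1+S_0|t|)^{-2}(1+\mu j\min\{|t|,\sigma\})^{-2}.
\]
Since $\mu\le S_0$ and $\mu J/S_0=L^{9/2}$, it follows that
\begin{equation}\label{eq:Ij}
\iota_j:=\mu\int_{t_3}^0e^{-\psi_j}\dif t\le\frac{C_0\mu}{S_0+\mu j},\qquad\sum_{j<J}\iota_j\le C_0\log L .
\end{equation}
In particular, $\psi_j=\phi-\phi_*$ on $[s_0,t_3]$, with a constant $|\phi_*|\le C_0\log L$ depending on $j$.

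Put $\gamma_0=\delta$ and $\gamma_{j+1}=\gamma_j\big(1+C_0'\mu/(S_0+\mu j)\big)$, where $C_0'$ is an absolute constant determined in Section \ref{sec:frame}. Then $\gamma_J\le\delta L^{C_0}$. \emph{We fix $b$ so that $\gamma_J\le1/L$.}

Consider the solutions of Proposition \ref{prop:cut}, dilated by factors between $1$ and $4^{2L}\le e^{3L}$. Let $Z_2=e^{CL}\ge e^{100L}$ bound their supports and $C^1$ norms, as well as $\exp(2+\int_{s_0}^{s_2}|\dot\phi|)$. Its exponent does not depend on $B_3$. Let $H\ge Z_2^{100}$ be a sufficiently large power of $Z_2$, and put $\eta=H^{-1/4}$. We fix $B_3$ so that $e^{B_3L}\ge H^{500}$.

Let $A_j$ be the velocity gradient at the origin after $j$ steps. Our induction hypothesis, which holds for $j=0$, is the following.
\begin{itemize}
\item[$(H_j)$] On $[s_0,t_3]$ we have $|A_j-\dot\phi\,\Sigma|\le j\eta$. On $[t_2,0]$, $A_j$ has a frame $g=\Theta e^{\psi_j\Sigma}$, with $|\Theta-I|\le j\eta$ on $[t_2,t_3]$ and $|\Theta-I|\le\gamma_j$ on $[t_3,0]$.
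\end{itemize}
At each step we shall also prove
\begin{equation}\label{eq:step}
|A_{j+1}-A_j-(\dot\psi_{j+1}-\dot\psi_j)\Sigma|\le\eta+C_0\mu\gamma_je^{-\psi_j}\one_{[t_3,0]}.
\end{equation}
Together with \eqref{eq:Ij}, \eqref{eq:nest2} and (E2), this keeps $\int\|\nabla u\|_\infty\le C_1L$ with a fixed $C_1\ge B_3$. Thus Lemma \ref{lem:nest} applies with constants independent of $j$.

\subsection{Arranging the pieces}

\begin{prop}\label{prop:layer}
Assume $(H_j)$. There is a layer $\zeta$ for $A_j$ on $[s_0,0]$ such that:
\begin{enumerate}[(a)]
\item $\zeta(s_0)$ differs by at most $C_0e^{-L}$ from a sum of $4L+2$ dilated and translated copies of $\pm\beta$. The discs concentric with their supports and $e^L$ times larger are disjoint from each other and from $D_1$.
\item $\big|\nabla w(t,0)-(\dot\psi_{j+1}-\dot\psi_j)\Sigma\big|\le H^{-3/10}+C_0\mu\gamma_je^{-\psi_j}\one_{[t_3,0]}$.
\end{enumerate}
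\end{prop}

\begin{proof}
\emph{Step 1: definition of the layer.} Let $\Rc_i=\Rc$ for even $i$, and let $\Rc_i$ be the reflection of $\Rc$ in the horizontal axis for odd $i$. In a diagonal background, the reflection of a solution in an axis is again a solution after a change of sign. So by reflecting, translating and dilating the solution of Proposition \ref{prop:cut}, we obtain solutions $\zeta_i$, $1\le i\le2L$, which cut out the rectangle $4^i\Rc_i$ with vorticity $(-1)^{i+1}M$.

Let $\zeta_0$ be one more copy, dilated so that the means of $\zeta_0,\dots,\zeta_{2L}$ add up to zero. Put $z_i=(0,4^iH)$ for $i\ge1$, and $z_0=(H,H)$. Extend $g$ to $[s_0,0]$ as a solution of $\dot g=A_jg$, and define on $[s_0,s_2]$
\[
\bar\zeta^b(t,x)=\sum_{i=0}^{2L}\sum_\pm\zeta_i\big(t,\pm x-g(t)z_i\big).
\]

Let $f$ be odd, equal to $0$ on $[0,2]$, and equal to $-4^iH$ on $4^i[\frac34,\frac94]$ for $1\le i\le2L$. Let $\zeta^c$ be the wave of Lemma \ref{lem:wave} on $[s_2,0]$, with $r=Z=H^2$. We define $\zeta=\zeta^b+\zeta^c$ to be the solution on $[s_0,0]$ that equals $\bar\zeta^b+\zeta^c$ at time $s_2$. It is a layer by \eqref{eq:Lip}. The mass of $\zeta^b$ is at most $Z_2^4$.

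\emph{Step 2: the interval $[s_0,s_2]$.} Here $|g^{\pm1}|\le Z_2$. So the centers $\pm gz_i$ are at distance at least $H/Z_2$ from each other and from the origin. Compare $\zeta$ with the sum of $\bar\zeta^b$ and of the wave transported by $A_jx$. The residual comes from $A_j-\dot\phi\,\Sigma$, from the interaction of different copies, and from the wave. Hence
\[
\|\Ec\|_2\le Z_2^{C_0}\big(J\eta+H^{-1}+\lambda_*^{-1/3}\big).
\]
If $H$ is a large power of $Z_2$, Lemma \ref{lem:stab}(b) gives (a).

By Gr\"onwall's inequality, $\zeta^b$ stays at distance at least $H/Z_2^2$ from the origin. It therefore contributes at most $1/H$ to $\nabla w(t,0)$. By \eqref{eq:Lip}, the same is true of the wave, on all of $[s_0,0]$. This proves (b) up to time $s_2$.

\emph{Step 3: the motion of the pieces.} We now work on $[s_2,0]$ in the frame $g$. Here $\lambda\ge L^{-C}$, and $\lambda\ge1/e$ after $t_3$. Note that $|g(s_2)-I|\le J\eta$.

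We call \emph{pieces} the $4L$ sets that correspond to $G$ in the copies with $i\ge1$. The rest of $\zeta^b$, including the copies of $\zeta_0$, satisfies
\[
\int\frac{|\zeta^b|}{1+|a_1|}\dif a\le e^{-90L}\qquad\text{at time }s_2 .
\]
Its particles are called \emph{far} if $|a_1|\ge e^{10L}$ at that time, and exceptional otherwise. The exceptional mass is at most $2e^{-80L}$.

Far particles satisfy $|X_1-a_1|\le|a_1|/2$ at all times. Indeed, assume this up to some time, and take a far particle with $|a_1|=s$. The particles with initial abscissa in $[-8s,8s]$ have mass at most $Ms$. By \eqref{eq:massg} they induce a horizontal velocity of at most $L^Cs^{1/2}$. By \eqref{eq:kernel}, the others induce at most $1$. So the assumption improves. It follows that far particles induce a velocity of at most $1$ on $\{|a_1|\le e^{4L}\}$.

We apply Lemma \ref{lem:most} to the pieces, with $r_i=4^i$. A good particle stays in an interval on which $f$ is constant. Hence it lies within $C_0\delta4^i$ of
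\begin{equation}\label{eq:position}
\pm4^i\big(\Rc_i+h(t)e_2\big),\qquad h(t)=H\int_t^0\theta .
\end{equation}
This gives (1). In (2), the pieces with $i'\le i$ contribute at most $CML4^i$ by \eqref{eq:box}.

For $i'>i$ we use evenness. At each time either $\lambda\ge1/e$ or $h\ge H/2$. So $\varrho:=\lambda^{1/2}+\lambda^{-1/2}h$ satisfies $|g^{-1}|\le C_0\varrho$. Let $x$ and $x'$ be the positions, in the original coordinates, of good particles of the pieces $i$ and $i'$. By \eqref{eq:position}, $|x|\le C_04^i\varrho$ and $|x\pm x'|\ge4^{i'}\varrho/C_0$. Therefore
\[
|g^{-1}|\,|K(x-x')+K(x+x')|=\frac{|g^{-1}|\,|x|}{\pi|x-x'||x+x'|}\le C_04^{i-2i'}.
\]
Each $i'>i$ thus contributes at most $C_0M4^i$, and (2) holds. We conclude that the bad mass is at most $2e^{-80L}$.

\emph{Step 4: no vorticity reaches the origin.} Let $t^-$ be the last time before $t_3$ with $\lambda=H$, and $t^+$ the first such time after $t_3$. Outside $[t^-,t^+]$ we have $\lambda\le L^CH$. By \eqref{eq:massg} and \eqref{eq:shear}, each particle of $\zeta^b$ moves vertically by at most $H^{3/5}$ there. Inside $[t^-,t^+]$, it moves horizontally by at most $H^{-1/3}$.

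Let $y$ be the abscissa of a particle at time $t^-$. We claim that on $[t^-,t^+]$ its height stays within
\[
d(y)=H^{2/3}\exp\big(L^2(|y|-1)_+\big)
\]
of the height of the center $\pm z_i$ of its copy. For $|y|\ge3/2$ this is trivial, since $\zeta^b$ stays in $D_{3H^2}$.

Let $|y|\le3/2$, so that $f(X_1)=0$, and assume the claim up to some time. The particles with $|y'-y|\le L^{-2}$ lie in $4L+2$ squares of side $C_0d(y)$. The others are at horizontal distance at least $L^{-2}/2$. By \eqref{eq:box} and \eqref{eq:kernel},
\[
|W_2^b|\le CML^2d(y)+CL^2Z_2^4 ,
\]
and the claim follows by continuity.

Particles with $|y|\le1$ thus stay at all times in $4L+2$ horizontal bands of thickness $4H^{2/3}$, on which $|a_2|\ge H/2$. The same holds for all particles before time $t^-$. Since $\int|ga|^{-2}\dif a_1=\pi/|a_2|$, they contribute at most $CMLH^{-1/3}$ to $\nabla w(t,0)$.

Particles with $|y|\ge1$ satisfy
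\begin{equation}\label{eq:away}
|x(t)|\ge\lambda(t)^{1/2}/C_0\qquad\text{for }t\ge t^- .
\end{equation}
This is clear up to $t^+$. Afterwards, $\xi=\Theta^{-1}x$ satisfies $|\dot\xi|\le(\frac12|\dot\psi_j|+CML)|\xi|$, because $w(t,0)=0$. Since $\int_{t^+}^t|\dot\psi_j|\le\psi_j(t^+)-\psi_j(t)+2$, \eqref{eq:away} persists. On $[t^-,t^+]$ these particles contribute at most $C_0Z_2^4/H$, and also $\mu F(\psi_j)\le1/H$. This proves (b) up to time $t^+$.

\emph{Step 5: the interval $[t^+,0]$.} By \eqref{eq:away} and Step 3, the far, exceptional and bad particles with $|y|\ge1$ contribute at most $e^{-L}/\lambda$.

Now $h\le\delta$. The good part of the $i$-th piece has the right sign, is bounded by $M$, and has almost full mass. By \eqref{eq:position}, it differs from $(-1)^{i+1}M\one_{4^i\Rc_i}$ by at most $C_0\delta M16^i$ in $L^1$. On its support,
\[
|\nabla K(ga)|\le C_016^{-i}/\lambda,\qquad|\nabla K(ga)-\nabla K(e^{\psi_j\Sigma}a)|\le C_0\gamma_j16^{-i}/\lambda .
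\]
Up to a total error $C_0\mu\gamma_j/\lambda$, we may therefore replace the pieces by exact rectangles, and $\Theta$ by $I$.

The contribution of a rectangle is invariant under dilations. So two consecutive indices together contribute as much as the extension of $-M\one_\Rc$ that is odd in both variables, namely $-MF(\psi_j)\Sigma$. There are $L$ such pairs, and (b) follows.
\end{proof}

\subsection{Restoring the frame}\label{sec:frame}

We nest the layer of Proposition \ref{prop:layer}, and call $\hat A$ the new gradient at the origin. The errors made near time $t_3$ are small, but the background amplifies them into a large shear. We cancel this shear with Lemma \ref{lem:long}.

Write $\psi=\psi_{j+1}$ and $\eta'=L^CH^{-3/10}$, where $C$ may increase from line to line. On $[t_2,0]$, a vector $\Theta\xi$ solves $\frac{\mathrm d}{\mathrm dt}(\Theta\xi)=\hat A\Theta\xi$ if and only if
\[
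\dot\xi=(\dot\psi\,\Sigma+B)\xi,\qquad B=\Theta^{-1}(\hat A-A_j)\Theta-(\dot\psi-\dot\psi_j)\Sigma .
\]
The matrix $B$ is traceless. By Proposition \ref{prop:layer}(b) and \eqref{eq:nest1},
\[
|B|\le\eta'+C_0\mu\gamma_je^{-\psi_j}\one_{[t_3,0]}.
\]
Let $\xi^0,\xi^-,\xi^+$ be the solutions with
\[
e^{\psi/2}\xi^0=e_2\text{ at }t_3,\qquad e^{-\psi/2}\xi^-=e_1\text{ at }t_2,\qquad e^{-\psi/2}\xi^+=e_1\text{ at }0 .
\]

We solve for $e^{\psi/2}\xi^0$ moving away from $t_3$, and for $e^{-\psi/2}\xi^\pm$ moving towards $t_3$. For $B=0$ the propagators are then $\operatorname{diag}(e^{\psi(t)-\psi(t')},1)$ and $\operatorname{diag}(1,e^{\psi(t')-\psi(t)})$. They are bounded by $L^C$ on $[t_2,t_3]$, and by $e$ on $[t_3,0]$. Duhamel's formula gives
\begin{equation}\label{eq:cols}
\begin{aligned}
|e^{\psi/2}\xi^0-e_2|+|e^{-\psi/2}\xi^--e_1|&\le\eta'&&\text{on }[t_2,t_3],\\
|e^{\psi/2}\xi^0-e_2|+|e^{-\psi/2}\xi^+-e_1|&\le\eta'+C_0\gamma_j\iota_j&&\text{on }[t_3,0].
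\end{aligned}
\end{equation}
At time $t_3$, the second component of $e^{-\psi/2}\xi^+$ is at most
\[
C_0\int_{t_3}^0e^{\psi(t)-\psi(t_3)}|B|\dif t\le C_0\int_{t_3}^0e^{\psi_j(t)-\psi_j(t_3)}|B|\dif t\le\eta' .
\]
Multiply $\xi^\pm$ by constants so that $\det(\xi^\pm,\xi^0)=1$. This preserves the above estimates. Then $\xi^+=\xi^-+s\xi^0$ for a constant $s$, and evaluating at $t_3$ gives $|s|\le\eta'e^{\psi(t_3)}$.

Let $\hat g=\Theta\,(\xi^-,\xi^0)$, extended to $[s_0,0]$ as a solution. Put
\[
\alpha=s\Big(\int_{t_2}^0|\hat ge_2|^{-2}\Big)^{-1},\qquad s(t)=\alpha\int_{t_2}^t|\hat ge_2|^{-2}.
\]
Then $|\alpha|\le\eta'$. Nest the layer of Lemma \ref{lem:long} for $\hat A$, $\hat g$ and $\alpha$, with $C'=10C_1$, and call $A_{j+1}$ the result. The matrix that multiplies $\alpha$ in that lemma has norm $1$. So \eqref{eq:step} holds, and with it the first part of $(H_{j+1})$.

If we disregard an error of $2e^{-10C_1L}$ in $A_{j+1}$, a fundamental solution is $\Theta\,(\xi^-+s(t)\xi^0,\ \xi^0)$. Its first column can also be written as $\Theta(\xi^++(s(t)-s)\xi^0)$. By almost monotonicity,
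\[
|s(t)|\le\eta'e^{\psi(t)}\ \text{ on }[t_2,t_3],\qquad|s(t)-s|\le\eta'e^{\psi(t)}\ \text{ on }[t_3,0].
\]
By \eqref{eq:cols}, this fundamental solution equals $\Theta^+e^{\psi\Sigma}$, with $|\Theta^+-\Theta|\le\eta'+C_0\gamma_j\iota_j\one_{[t_3,0]}$. The disregarded error changes $\Theta^+$ by at most $e^{-5C_1L}\le\eta'$. Since $\eta'\ll\eta$, and $\eta$ is exponentially small, \eqref{eq:Ij} gives $(H_{j+1})$ for a suitable absolute constant $C_0'$.

\subsection{Proof of Theorem \ref{thm:amplifier}}

Carry out the $J$ steps, taking the first scale $d$ so small that all the new layers are supported in $D_{e^{-JL}}$. Let $\omega$ be the resulting solution on $[s_0,0]$. It satisfies $|\nabla\omega|\le e^{CJL}$. Define $k$ by $L^k=JL$, so that $S=\mu J$.

\emph{The strain.} For $-1/S\le t\le0$ we have $-1\le\psi_j\le2$, so $\dot\psi_J\le4S_0-c_0S$. Summing \eqref{eq:step} gives $\partial_1u_1(t,0)\le-c_0S/4$. The $C^{1/2}$ seminorm of $\nabla u$ is at most $e^{CJL}$. Hence (c) holds with $c_*=c_0/5$, if $C_*$ is large.

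\emph{The seminorm at time $s_0$.} At this time $\omega$ is the sum of three terms:
\begin{itemize}
\item the engine;
\item at most $L^C$ copies of $\pm\beta$, which remain disjoint when enlarged by the factor $e^L$;
\item a remainder made of $2J$ functions bounded by $C_0e^{-L}$, each a dilate of a function of exponential size.
\end{itemize}
If $f$ is one of the last functions, then $[f]_p^p\le(2\|f\|_\infty)^{p-3}[f]_3^3\le C_pe^{(C-p)L}$. Together with (E1), \eqref{eq:beta} and \eqref{eq:semi}, this gives
\begin{equation}\label{eq:cost}
[\omega(s_0)]_p\le C_pL^{C/p-1/2}\qquad\text{for }p\ge C_*.
\end{equation}

\emph{Earlier times.} Solve the Euler equation backwards from $s_0$ to $-\Gamma L^{-1/2}$. Put $V(t)=\int_t^{s_0}\|\nabla u\|_\infty$, and assume for the moment that $V\le\sqrt L$. We bound the velocity gradient of the three transported terms.

By \eqref{eq:log}, the remainder contributes at most $1$.

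Write $\beta$ as a sum of $L$ Lipschitz functions, the $i$-th being supported in $\overline{D_{e^{1-i}}}$, bounded by $C_0M/L$, and of slope at most $C_0e^iM/L$. Applying \eqref{eq:log} to each, we see that one transported copy of $\beta$ contributes at most $C_0M(1+V)$. Outside the image of its enlarged disc it contributes at most $Me^{-L}$. These images are disjoint, so all the copies together contribute at most $C_0M(1+V)$.

The transported engine has gradient at most $e^{CJ}$, so its velocity has Lipschitz constant at most $CJ$. By \eqref{eq:mass}, it solves the Euler equation up to a residual of size $CMe^{-JL}$. By Lemma \ref{lem:stab}(b), it contributes at most $\|\nabla u^e\|_\infty+1$.

Altogether, $|\dot V|\le\|\nabla u^e\|_\infty+C_0M(1+V)$. By (E2) and Gr\"onwall's inequality, $V\le Ce^{C_0\Gamma}\log L$, which justifies the assumption for large $L$. Now (a) is clear, and (b) follows from \eqref{eq:cost} and \eqref{eq:semi}.\qed

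\section{Admissible subsolutions}\label{sec:sub}

We now prove Theorem \ref{thm:main}. We use the h-principle of De Lellis and Sz\'ekelyhidi \cite[Proposition 2]{DS}, in the form stated in \cite[Theorem 3.1]{Mengual} and with $\Omega=(0,T]\times\R^2$. We write $\mathring P$ for the traceless part of a symmetric matrix $P$.

\begin{thm}[H-principle]\label{thm:HP}
Let $(\bar v,\bar\sigma,\bar q)\in C_t(L^2\times L^1\times L^1)$, with $\bar\sigma$ symmetric and traceless, solve weakly
\[
\partial_t\bar v+\Div\bar\sigma+\nabla\bar q=0,\qquad\Div\bar v=0,\qquad\bar v|_{t=0}=v^\circ .
\]
Let $e\in C_tL^1$. Suppose that for $t>0$ the functions $\bar v,\bar\sigma,e$ are continuous and $\lambda_{\max}(\bar v\otimes\bar v-\bar\sigma)<e$. Then \eqref{eq:IE} has infinitely many weak solutions $v\in C_tL^2$ with $\frac12|v|^2=e$ for $t>0$.
\end{thm}

\subsection{The datum}

Fix $\varepsilon>0$ so small that
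\begin{equation}\label{eq:eps}
c_*>2(e^{21\varepsilon}-1),
\end{equation}
and put $r_n=e^{-\varepsilon n}$. From now on constants may depend on $\varepsilon$ and $T$, and $n\ge n_0$ with $n_0$ large.

Let $L_n$ be the largest integer with $N_n:=C_*L_n^k\le\varepsilon n/10$. Put
\[
S_n=L_n^{k+1/2},\qquad T_n=\sum_{i\ge n}\frac1{S_i}.
\]
Since $S_n$ is comparable to $n^{1+1/(2k)}$, the series converges, and $T_n$ is comparable to $L_n^{-1/2}$. So $1/L_n\le T_n\le\Gamma L_n^{-1/2}$ for a fixed $\Gamma$.

Let $\omega_n$ be the solution of Theorem \ref{thm:amplifier} with $L=L_n$, and let $O$ be the rotation by $\pi/2$. Define
\[
\omega^\circ(x)=\sum_{n\ge n_0}\sum_{i=0}^3\omega_n\Big(-T_n,\frac{O^ix-r_ne_1}{r_n^2}\Big),\qquad v^\circ=K*\omega^\circ .
\]
The summands have zero mean and disjoint supports, which accumulate only at the origin. Since $|\omega_n|\le n^{1/2}$, we have $\|\omega^\circ\|_q\le Cq^{1/2}$ for all $q\ge1$. By \eqref{eq:semi},
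\[
[\omega^\circ]_p^p\le C_p\sum_{n\ge n_0}L_n^{C_\Gamma-p/2}<\infty\qquad\text{for }p\ge p_0:=\max\{C_*,\,2C_\Gamma+4k\}.
\]
By Calder\'on--Zygmund theory, $v^\circ\in L^2\cap W^{1+2/p,p}$ for these $p$. Its norm tends to zero as $n_0\to\infty$.

\subsection{A solution with large strain}

Let $\varphi_n\ge0$ be a standard mollifier of radius $r_n^2e^{-N_n}\ge r_n^3$.

\begin{lemma}\label{lem:glue}
There is a global solution $u$ with datum $v^\circ$, invariant under $O$, with $\|\operatorname{rot}u(t)\|_q\le Cq^{1/2}$ for all $q\ge1$. There are also Lipschitz curves $x_n$ such that
\begin{equation}\label{eq:strain}
\int\varphi_n(x-x_n(t))\,\partial_1u_1(t,x)\dif x\le-c_*S_n+2\qquad\text{for }T_{n+1}\le t\le T_n .
\end{equation}
\end{lemma}

\begin{proof}
Truncate the sum over $n$, and consider the corresponding smooth solution. Assume that, up to some time $t\le1$, every transported summand of index $n$ stays within $r_n^{3/2}$ of its initial center.

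Let $U_n$ be the velocity induced by all summands other than the one centered at $r_ne_1$. If $r_i\ge4r_n$, the four summands of index $i$ induce a field which is harmonic and irrotational in $D_{r_i/2}$. By symmetry, it vanishes at the origin together with its gradient. Its second derivatives there are at most $Ci^{1/2}r_i$, which is summable. The remaining summands have total mass at most $Cn^{1/2}r_n^4$, and are at distance at least $r_n/C$. Hence
\[
|U_n|\le Cr_n^2,\qquad|\nabla U_n|\le Cr_n\qquad\text{for }|x-r_ne_1|\le r_n^{3/2}.
\]
By \eqref{eq:mass}, the velocity of the summand itself is at most $Cn^{1/2}r_n^2$. So the assumption holds on all of $[0,1]$.

Let $x_n$ be the integral curve of $U_n$ starting from $r_ne_1$. In the variable $(x-x_n(t))/r_n^2$, the summand solves the Euler equation with a residual $\|\Ec\|_2\le Cn^{1/2}r_n^{1/2}$. By Lemma \ref{lem:stab}(a), for $t\le T_n$ its velocity differs from $K*\omega_n(t-T_n)$ in $L^2$ by at most
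\[
Ce^{C_*L_n}n^{1/2}r_n^{1/2}\le e^{-3N_n}.
\]
An integration by parts and Theorem \ref{thm:amplifier}(c) now give \eqref{eq:strain}, uniformly in the truncation.

By the compactness theorem of DiPerna and Majda \cite{DiPernaMajda}, a subsequence of the truncated solutions converges locally uniformly to a global solution. The curves converge along a diagonal subsequence, and \eqref{eq:strain} passes to the limit.
\end{proof}

\subsection{The energy}

Let $0\le\chi_n\le1$ be smooth and supported in $(T_{n+1},T_n)$, with $\int\chi_n\ge1/(2S_n)$. Let $R_n$ be the sum of the four rotations of the tensor
\[
r_n^{20}\,\chi_n(t)\,\varphi_n(x-x_n(t))\,e_1\otimes e_1 .
\]
Then $R_n\ge0$, $|\nabla^2R_n|\le1$, $\|\Div R_n\|_2\le r_n^{13}$, and $\frac12\int\operatorname{tr}R_n\le2r_n^{20}$.

Let $v_n=u$ up to time $T_{n+1}$. Continue it as an $O$-invariant solution of
\[
\partial_tv_n+\Div(v_n\otimes v_n+R_n)+\nabla\pi_n=0,\qquad\Div v_n=0,
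\]
obtained by the same compactness argument. On $[0,T]$, the vorticities of $u$ and of all the $v_n$ have zero mean, lie in a fixed disc, and are uniformly bounded in each $L^q$. Hence the velocities are continuous and bounded by $C(1+|x|)^{-2}$, and the usual energy identities are valid. In particular, $u$ has constant energy $E_0$.

We compare $v_n$ with $u$ by Yudovich's method. The function $y=\|v_n-u\|_2$ satisfies
\[
\dot y\le C\|\nabla u\|_q\,y^{1-2/q}+r_n^{13},\qquad\|\nabla u\|_q\le Cq^{3/2}\qquad(q>2).
\]
Take $q=n$. On $[T_{n+1},T_n]$ we get $y^{2/n}\le e^{-26\varepsilon}+Cn^{1/2}/S_n$, and so $y\le r_n^{12}$. Therefore \eqref{eq:strain} holds for $v_n$ with right-hand side $-c_*S_n/2$. Since $\frac{\mathrm d}{\mathrm dt}\frac12\|v_n\|_2^2=\int R_n:\nabla v_n$, the energy of $v_n$ is nonincreasing, and
\begin{equation}\label{eq:loss}
\tfrac12\|v_n(t)\|_2^2\le E_0-c_*r_n^{20}\qquad\text{for }t\ge T_n .
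\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}

Take $n_0$ so large that $\vartheta:=1-\sum r_n>0$, and form the averages
\[
\bar v=\vartheta u+\sum_nr_nv_n,\qquad P=\vartheta\,u\otimes u+\sum_nr_n(v_n\otimes v_n+R_n).
\]
These are continuous and bounded, and $|P|\le C(1+|x|)^{-4}$. By the invariance under $O$ we have $\int\mathring P\dif x=0$. So $\mathring P$ is continuous in time with values in the Hardy space $\mathcal H^1$, and $\bar q=-\Delta^{-1}\Div\Div\mathring P$ belongs to $C_tL^1$. The triple $(\bar v,\mathring P,\bar q)$ solves the linear system in Theorem \ref{thm:HP}. By convexity $P\ge\bar v\otimes\bar v$, that is,
\[
\lambda_{\max}(\bar v\otimes\bar v-\mathring P)\le\tfrac12\operatorname{tr}P .
\]

Let $\mathcal D(t)=E_0-\frac12\int\operatorname{tr}P\dif x$. This function is continuous and vanishes at $t=0$. For $T_{n+1}\le t\le T_n$, only $R_n$ can be nonzero, and \eqref{eq:loss} holds for all indices $i>n$. By \eqref{eq:eps},
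\[
\mathcal D(t)\ge c_*\sum_{i>n}r_i^{21}-2r_n^{21}=\Big(\frac{c_*}{e^{21\varepsilon}-1}-2\Big)r_n^{21}>0 .
\]
For $t\ge T_{n_0}$ all the stresses vanish, and again $\mathcal D(t)>0$.

Let $G$ be a Gaussian with unit integral, and put $e=\frac12\operatorname{tr}P+\mathcal D(t)G(x)$. Theorem \ref{thm:HP} gives infinitely many bounded solutions $v\in C_tL^2$ with datum $v^\circ$ and constant energy $E_0$. To obtain strictly decreasing energy, replace $\mathcal D(t)$ in the definition of $e$ by $\mathcal D(t)-\frac t{2T}\min_{[t,T]}\mathcal D$.\qed

\end{document}
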